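# Intersections of Two Halfspaces Have Exponential Sign-Rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a matrix of sign-rank at most $n+1$ whose AND with a second copy of itself has sign-rank $2^{\Theta(n)}$. As a result, the communication class $\mathsf{UPP}^{cc}$ is not closed under intersection: there is a problem on $N$-bit inputs with unbounded-error cost $O(\log N)$ for which the AND of two instances costs $\Theta(\sqrt N)$. The best previous lower bound was $\Omega(\log^2 N)$. It also follows that a feature map which turns every intersection of two halfspaces over $\mathbb R^n$ into a halfspace needs $2^{\Omega(n)}$ features. The proof adapts the "lock and key" argument recently introduced for halfspace testing.

## 1 Introduction

Suppose that two conditions can each be checked by a linear classifier in low dimension. How many dimensions does it take to check both at once?

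We allow the second classifier to use any features it likes, so the question is about *sign-rank*. The sign-rank $\operatorname{rank}_\pm(M)$ of a $\pm1$ matrix $M$ is the least $r$ for which there are vectors $u_i,v_j\in\mathbb R^r$ with
$$M_{ij}\,\langle u_i,v_j\rangle>0\qquad\text{for all } i,j .$$
If the rows are concepts and the columns are examples, this is the *dimension complexity* of the concept class: the fewest features that make every concept a halfspace.

Sign-rank also has a meaning in communication complexity. Alice holds a row, Bob holds a column, and using private coins they must output the entry correctly with probability greater than $1/2$. The cost $\mathsf{UPP}(M)$ of this task equals $\log_2\operatorname{rank}_\pm(M)$ up to an additive constant [PS86]. The problems on $N$-bit inputs with cost $\operatorname{polylog}N$ form the class $\mathsf{UPP}^{cc}$ [BFS86], an analogue of $\mathsf{PP}$.

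Negating a matrix does not change its sign-rank, and taking an XOR at worst multiplies sign-ranks. So what about AND? The class $\mathsf{PP}$ is closed under intersection [BRS95], but the same question for $\mathsf{UPP}^{cc}$ has remained open [GPW18, BMT21].

We show that AND can increase sign-rank exponentially, and that ordinary halfspaces are an example. Let $W=2^{8n}$ and $\mathcal I=\{-W,\dots,W-1\}$. The matrix $F_n$ has rows $a\in\mathcal I^n$ and columns $(x,y)\in\mathcal I^n\times\mathcal I$, and
$$F_n(a,(x,y))=+1\iff y\ge a^\top x .$$
The matrix $F_n\wedge F_n$ is indexed by pairs of rows and pairs of columns, and is $+1$ exactly when both entries are $+1$.

> **Theorem 1.1.** The matrix $F_n$ has sign-rank at most $n+1$, while
> $$\operatorname{rank}_\pm(F_n\wedge F_n)=2^{\Theta(n)} .$$
> The lower bound holds even when the two copies share the same $x$.

**Corollary 1.2.**

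1. *There is a problem $F$ on $N$-bit inputs with $\mathsf{UPP}(F)=O(\log N)$ and $\mathsf{UPP}(F\wedge F)=\Theta(\sqrt N)$. Hence $\mathsf{UPP}^{cc}$ is not closed under intersection.*
2. *$\mathsf{UPP}^{cc}$ is closed under a fixed Boolean operation $g$ if and only if $g$ is affine over $\mathbb F_2$.*
3. *Intersections of two halfspaces have dimension complexity at least $2^{\Omega(n)}$ over $\mathbb R^n$, and at least $2^{\Omega(\sqrt N)}$ over $\{\pm1\}^N$.*

**Comparison to prior work.** The question is well understood when the features must be low-degree monomials. Minsky and Papert [MP69] showed that the AND of two majorities has unbounded threshold degree, and O'Donnell and Servedio [OS10] made this quantitative. Sherstov [She13a, She13b] then found two halfspaces on $\{\pm1\}^N$ whose intersection has threshold degree $\Omega(N)$.

For arbitrary features, the best bound we know of is due to Bun, Mande, and Thaler [BMT21]. They gave a problem with $\mathsf{UPP}(F)=O(\log N)$ and $\mathsf{UPP}(F\wedge F)=\Theta(\log^2N)$, so that intersections of two majorities have dimension complexity $N^{\Omega(\log N)}$. This is tight for majorities [KOS04]. They presented it as a first step towards showing that $\mathsf{UPP}^{cc}$ is not closed under intersection. Their proof follows the method of Razborov and Sherstov [RS10], which combines Forster's theorem [For02] with a suitable dual polynomial.

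We also use Forster's theorem, but we construct no dual polynomial. Our main tool comes from the lower bound for halfspace testing of Chen, Ferreira Pinto Jr., Harms, Patel, and Servedio [CFHPS26]. They hide a small payload $b$ by appending $\lfloor a^\top x\rfloor+b$ to a random point $x$, where $a$ is a random key. A halfspace built from $a$ reads the payload. A tester with few samples cannot, because a change in the payloads can be absorbed by a small shift of the key. We apply this shift to two examples and differentiate it $\Omega(n)$ times. The conclusion is that a normalized low-rank matrix, averaged over locked examples, is a very smooth function of the payload.

**Qualitative significance of these improvements.** First, a bound of $\log^2N$ is consistent with closure, since the class allows polylogarithmic cost. Only a superpolylogarithmic bound separates the behavior of $\mathsf{UPP}^{cc}$ from that of $\mathsf{PP}$.

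Second, a standard way to learn a class is to embed it into halfspaces and solve a linear program. Degree lower bounds rule out one choice of embedding. Corollary 1.2 rules out every exact embedding of dimension $2^{o(n)}$ for two halfspaces over $\mathbb R^n$.

Two questions remain. On the hypercube we do not close the gap between $2^{\Omega(\sqrt N)}$ and the trivial bound $2^N$. We also do not decide whether Boolean combinations of matrices of *constant* sign-rank have constant sign-rank [HHPTZ22].

## 2 Lower Bound Proof

Let $M_n$ be the submatrix of $F_n\wedge F_n$ in which the two copies share $x$. Its rows are matrices $A\in\mathcal I^{n\times2}$, and its columns are pairs $(x,y)\in\mathcal I^n\times\mathcal I^2$. An entry is $+1$ exactly when both coordinates of $y-A^\top x$ are nonnegative. We prove that, for all sufficiently large $n$,
$$r:=\operatorname{rank}_\pm(M_n)\ge 2^{n/1000}.$$

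Throughout, we set
$$k=\left\lfloor\frac{n-1}{6}\right\rfloor,\qquad \delta=2^{-20k},\qquad \tau=\frac{\sqrt k}{10}.$$
Unmarked norms are Euclidean (Frobenius for matrices). For $b\in\mathbb R^2$, let $\mathrm{And}(b)=+1$ if $b_1,b_2>0$, and $\mathrm{And}(b)=-1$ otherwise.

### 2.1 Lower Bound "Lock and Key" Construction

We use a continuous, two-key version of the lock of [CFHPS26]. A *key* is a matrix $A\in\mathbb R^{n\times2}$. For a unit vector $x\in\mathbb S^{n-1}$ and a *payload* $b\in\mathbb R^2$, define
$$\mathrm{Lock}_A(x,b)=(x,\;A^\top x+b).$$
The two halfspaces given by the columns of $A$ recover the signs of $b_1$ and $b_2$. Their intersection therefore labels this example $\mathrm{And}(b)$ whenever $b_1,b_2\neq0$.

A random key $\mathbf A$ has independent $\mathcal N(0,1)$ entries. A random point $\mathbf x$ is uniform on $\mathbb S^{n-1}$ and independent of $\mathbf A$.

A sign representation of $M_n$ is defined on integer inputs and has no preferred scale. The next proposition extends it to real inputs and normalizes it. Its proof is a routine use of rounding and Forster's theorem, and appears in Appendix A.

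**Proposition 2.1.** *For sufficiently large $n$, there are measurable maps $u:\mathbb R^{n\times2}\to\mathbb R^r$ and $v:\mathbb S^{n-1}\times\mathbb R^2\to\mathbb R^r$, with $\|u\|,\|v\|\le1$ everywhere, such that $P(A,z)=\langle u(A),v(z)\rangle$ satisfies the following.*

1. *For all $A$ and $x$, if $|b_1|,|b_2|\ge\delta/2$ then $\mathrm{And}(b)\cdot P(A,\mathrm{Lock}_A(x,b))\ge0$.*
2. *If $y\notin[-1,1)^2$ then $v(x,y)=0$.*
3. *If $y\in[-1,1)^2$ then $\mathbb E_{\mathbf A}|P(\mathbf A,(x,y))|\ge\frac1{4r}$ for every $x$.*

Let $\boldsymbol\xi$ be an independent random vector with a $C^\infty$ density supported in $[-\delta/2,\delta/2]^2$. Its only purpose is to let us differentiate under expectations. We study the average value of $P$ on examples with payload close to $b$:
$$\Phi(b)=\mathbb E_{\mathbf A,\mathbf x,\boldsymbol\xi}\Big[P\big(\mathbf A,\mathrm{Lock}_{\mathbf A}(\mathbf x,b+\boldsymbol\xi)\big)\Big].$$
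By item 1 of the proposition,
$$\mathrm{And}(b)\,\Phi(b)\ge0\qquad\text{whenever }|b_1|,|b_2|\ge\delta. \tag{1}$$

Our main lemma says that the lock prevents $\Phi$ from varying quickly. It uses only the bounds $\|u\|,\|v\|\le1$.

**Lemma 2.2 (Smoothness).** *The function $\Phi$ is infinitely differentiable. Every partial derivative $\partial^\alpha$ of order $j\le2k$ satisfies*
$$|\partial^\alpha\Phi(b)|\le2\sqrt{2^j\,j!}\qquad\text{for all }b\in\mathbb R^2. \tag{2}$$

The second lemma says that a function this smooth can have the signs of AND only by being almost zero.

**Lemma 2.3 (Flatness).** *Let $k$ be sufficiently large. If a smooth function $\Phi:\mathbb R^2\to\mathbb R$ satisfies (1), and satisfies (2) for all $j\le2k$, then*
$$|\Phi(b)|\le3\cdot2^{-k}\qquad\text{whenever }\|b\|_\infty\le\tau.$$

Item 3 of Proposition 2.1 says that $P$ has average magnitude $\Omega(1/r)$, so together these statements force $r$ to be exponential. We prove the two lemmas in Sections 2.2 and 2.3, and finish the argument in Section 2.4.

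### 2.2 Proof of Smoothness (Lemma 2.2)

#### 2.2.1 Proof Overview

The matrix $P$ depends on the key through an arbitrary function $u$, so we cannot shift the key straight away. We first remove $u$ by Cauchy–Schwarz. What remains is a bounded function of *two* examples locked with the same key.

This is the situation of [CFHPS26, Section 2.2]. Any change to the two payloads equals a shift of the key, found by solving a linear system. Derivatives in the payloads therefore become derivatives of the Gaussian density of the key. The shift is large only when the two points are nearly parallel, which is so unlikely in dimension $n$ that we can afford $\Omega(n)$ derivatives.

The lemma can also be viewed as a quantitative form of the classical fact that averaging over hyperplanes (the Radon transform) gains about $n/2$ derivatives.

#### 2.2.2 Proof

We start with a standard bound for Gaussian shifts.

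**Proposition 2.4.** *Let $h:\mathbb R^{n\times2}\to[-1,1]$ be measurable, and let $H(\Delta)=\mathbb E[h(\mathbf A+\Delta)]$. For any directions $V_1,\dots,V_m$ and any $\Delta$,*
$$|\partial_{V_1}\cdots\partial_{V_m}H(\Delta)|\le\sqrt{m!}\;\prod_{i=1}^m\|V_i\|.$$

*Proof.* By translating $h$, we may take $\Delta=0$. Write $H(\Delta)=\mathbb E[h(\mathbf A)L_\Delta(\mathbf A)]$, where
$$L_\Delta(A)=\exp\big(\langle A,\Delta\rangle-\|\Delta\|^2/2\big).$$
We have $\mathbb E[L_\Delta L_{\Delta'}]=e^{\langle\Delta,\Delta'\rangle}$. Differentiate this identity along $V_1,\dots,V_m$ in both $\Delta$ and $\Delta'$, at $\Delta=\Delta'=0$. This gives
$$\mathbb E\Big[\big(\partial_{V_1}\cdots\partial_{V_m}L_\Delta\big|_{\Delta=0}\big)^2\Big]=\sum_{\pi\in S_m}\prod_{i=1}^m\langle V_i,V_{\pi(i)}\rangle\le m!\prod_{i=1}^m\|V_i\|^2 .$$
The claim follows from Cauchy–Schwarz and $|h|\le1$. ∎

**Removing $u$.** Put $\tilde v(x,y)=\mathbb E[v(x,y+\boldsymbol\xi)]$. Then $\|\tilde v\|\le1$. Also $\tilde v$ is infinitely differentiable in $y$, and each of its derivatives is bounded uniformly in $(x,y)$. This justifies all exchanges of derivatives and expectations below, and shows that $\Phi$ is smooth.

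Let $G(A,b)=\mathbb E_{\mathbf x}[\tilde v(\mathrm{Lock}_A(\mathbf x,b))]$, so that $\Phi(b)=\mathbb E\langle u(\mathbf A),G(\mathbf A,b)\rangle$. For unit vectors $x,x'$, define
$$K_{x,x'}(b,b')=\mathbb E_{\mathbf A}\big\langle\tilde v(\mathrm{Lock}_{\mathbf A}(x,b)),\ \tilde v(\mathrm{Lock}_{\mathbf A}(x',b'))\big\rangle .$$
Let $\mathbf x'$ be an independent copy of $\mathbf x$. Since $\|u\|\le1$,
$$|\partial^\alpha\Phi(b)|^2\le\mathbb E_{\mathbf A}\|\partial_b^\alpha G(\mathbf A,b)\|^2=\mathbb E_{\mathbf x,\mathbf x'}\Big[\partial_b^\alpha\partial_{b'}^\alpha K_{\mathbf x,\mathbf x'}(b,b')\big|_{b'=b}\Big]. \tag{3}$$

**Shifting the key.** Fix $x,x'$ with $\rho=\langle x,x'\rangle\in(-1,1)$, which holds almost surely. Define
$$w=\frac{x-\rho x'}{1-\rho^2},\qquad w'=\frac{x'-\rho x}{1-\rho^2},\qquad\Delta=w\,b^\top+w'\,b'^\top .$$
Then $\Delta^\top x=b$ and $\Delta^\top x'=b'$. So, for every key $A$,
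$$\mathrm{Lock}_A(x,b)=\mathrm{Lock}_{A+\Delta}(x,0),\qquad\mathrm{Lock}_A(x',b')=\mathrm{Lock}_{A+\Delta}(x',0).$$
Hence $K_{x,x'}(b,b')=\mathbb E[h(\mathbf A+\Delta)]$, where
$$h(A)=\big\langle\tilde v(\mathrm{Lock}_A(x,0)),\ \tilde v(\mathrm{Lock}_A(x',0))\big\rangle\in[-1,1].$$

The shift $\Delta$ is linear in $(b,b')$. A derivative in a coordinate of $b$ or $b'$ is thus a derivative along one of the matrices $we_l^\top$ or $w'e_l^\top$, with $l\in\{1,2\}$. Each of these has norm $(1-\rho^2)^{-1/2}$. Proposition 2.4 with $m=2j$ gives
$$\big|\partial_b^\alpha\partial_{b'}^\alpha K_{x,x'}(b,b')\big|\le\sqrt{(2j)!}\,(1-\rho^2)^{-j}. \tag{4}$$

**Averaging over the two points.** The density of $\boldsymbol\rho=\langle\mathbf x,\mathbf x'\rangle$ is proportional to $(1-\rho^2)^{(n-3)/2}$. For $J_s=\int_{-1}^1(1-\rho^2)^s\,d\rho$ and $s>0$, integration by parts gives $J_{s-1}/J_s=1+\frac1{2s}$. Since $j\le2k\le(n-1)/3$,
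$$\mathbb E\big[(1-\boldsymbol\rho^2)^{-j}\big]=\prod_{i=1}^j\Big(1+\frac1{n-1-2i}\Big)\le\exp\Big(\frac j{n-1-2j}\Big)\le e .$$
Combining this with (3), (4), and $(2j)!\le4^j(j!)^2$, we get $|\partial^\alpha\Phi(b)|^2\le e\,2^jj!$. This proves Lemma 2.2. ∎

### 2.3 Proof of Flatness (Lemma 2.3)

#### 2.3.1 Proof Overview

On the four points $(\pm s_1,\pm s_2)$, a nonzero monomial takes four signs whose product is $+1$. The four values of AND have product $-1$. So at no scale $(s_1,s_2)$ can a single monomial dominate the Taylor expansion of $\Phi$.

We show that a low-order Taylor coefficient that is not tiny would produce such a scale. This is a Newton polygon argument, close in spirit to the threshold degree lower bounds of [MP69, OS10]. It loses a factor $2^{O(k^2)}$. We can afford the loss because Lemma 2.2 has no additive error term, and $\delta^k$ is small enough to absorb it.

#### 2.3.2 Proof

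Let $c_{ij}$ be the coefficient of $b_1^ib_2^j$ in the Taylor expansion of $\Phi$ at $0$. For $1\le\ell\le2k$, Taylor's theorem, (2), and $\ell!\ge(\ell/e)^\ell$ give
$$\Big|\Phi(b)-\sum_{i+j<\ell}c_{ij}b_1^ib_2^j\Big|\le\frac{(2\|b\|_\infty)^\ell}{\ell!}\cdot2\sqrt{2^\ell\,\ell!}\le2\Big(\frac{5\|b\|_\infty}{\sqrt\ell}\Big)^{\ell}. \tag{5}$$
We use this twice, first with $\ell=2k$ and then with $\ell=k$.

**The low-order coefficients are tiny.** For $i+j<2k$, let
$$m_{ij}=|c_{ij}|\,\delta^{i+j}\,16^{i^2+j^2}.$$
Let $(p,q)$ maximize $m_{ij}$, and write $m=m_{pq}$. Consider the four points
$$b=(\pm\delta\,16^{2p},\ \pm\delta\,16^{2q}).$$
At each of them,
$$|c_{ij}b_1^ib_2^j|=m_{ij}\,16^{\,p^2+q^2-(i-p)^2-(j-q)^2}.$$
So the $(p,q)$ term has magnitude $T=m\,16^{p^2+q^2}$. All the other terms with $i+j<2k$ have total magnitude at most
$$T\Big(\Big(\sum_{l\in\mathbb Z}16^{-l^2}\Big)^2-1\Big)\le\frac T2 .$$

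Put $s=\max(p,q)$. For large $k$, the remainder in (5) with $\ell=2k$ is at most $\|b\|_\infty^{2k}=(\delta\,16^{2s})^{2k}$.

Suppose this were less than $T/2$. Then at all four points $\Phi$ would be nonzero, with the same sign as $c_{pq}b_1^pb_2^q$. The product of the four signs would be $+1$. But all four points have $|b_1|,|b_2|\ge\delta$, so (1) says that the product is $-1$.

Therefore $T\le2(\delta\,16^{2s})^{2k}$, which gives
$$m\le2\,\delta^{2k}\,16^{4sk-s^2}\le2\,\delta^{2k}\,16^{4k^2}.$$
Recall that $\delta=16^{-5k}$. For $i+j<k$ we obtain
$$|c_{ij}|\le m\,\delta^{-k}\le2\,\delta^k\,16^{4k^2}=2\cdot16^{-k^2}.$$

**The function is tiny.** Let $\|b\|_\infty\le\tau=\sqrt k/10$, and apply (5) with $\ell=k$. The remainder is at most $2\cdot2^{-k}$. The Taylor polynomial has at most $k^2$ terms, each of magnitude at most $2\cdot16^{-k^2}k^{k/2}$. Their sum is at most $2^{-k}$ for large $k$. This proves Lemma 2.3. ∎

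### 2.4 Completing the Proof

Define
$$\Psi(b)=\mathbb E_{\mathbf A,\mathbf x,\boldsymbol\xi}\Big|P\big(\mathbf A,\mathrm{Lock}_{\mathbf A}(\mathbf x,b+\boldsymbol\xi)\big)\Big|\in[0,1].$$
We estimate its integral in two ways. For fixed $A,x,\xi$, substitute $y=A^\top x+b+\xi$. Items 2 and 3 of Proposition 2.1 give
$$\int_{\mathbb R^2}\Psi(b)\,db=\mathbb E_{\mathbf x}\int_{[-1,1)^2}\mathbb E_{\mathbf A}|P(\mathbf A,(\mathbf x,y))|\,dy\ge\frac1r. \tag{6}$$

For an upper bound, split the plane into three regions.

1. *$\|b\|_\infty\le\tau$ and $|b_1|,|b_2|\ge\delta$.* By item 1 of Proposition 2.1, the random variable defining $\Phi(b)$ never takes the sign opposite to $\mathrm{And}(b)$. So $\Psi(b)=|\Phi(b)|$. By Lemmas 2.2 and 2.3, this region contributes at most $12\tau^22^{-k}$.

2. *$\|b\|_\infty\le\tau$ and $\min(|b_1|,|b_2|)<\delta$.* This region has area at most $8\delta\tau$, and so contributes at most $8\delta\tau$.

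3. *$\|b\|_\infty>\tau$.* For fixed $A,x,\xi$, the integrand vanishes outside a square of area $4$. That square meets this region only if $\|A^\top x\|_\infty>\tau-2$. Since $\mathbf A^\top\mathbf x\sim\mathcal N(0,I_2)$, this region contributes at most $16e^{-(\tau-2)^2/2}$.

Together with (6), these bounds give
$$\frac1r\le12\tau^22^{-k}+8\delta\tau+16e^{-(\tau-2)^2/2}=e^{-(1-o(1))k/200}.$$
Since $k=(1-o(1))n/6$, we get $r\ge2^{n/1000}$ for large $n$. The matrix $M_n$ is a submatrix of $F_n\wedge F_n$, so this proves the lower bound in Theorem 1.1. ∎

## 3 Upper Bound Proof

The entry $F_n(a,(x,y))$ is the sign of $\langle(1,-a),(y+\frac12,x)\rangle$. Hence $\operatorname{rank}_\pm(F_n)\le n+1$.

For the AND we use the rational approximation method of Newman [New64] and Beigel, Reingold, and Spielman [BRS95]. We include the argument to show that our lower bound is tight.

**Proposition 3.1.** $\operatorname{rank}_\pm(F_n\wedge F_n)\le2^{O(n)}$.

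*Proof.* The entry $F_n(a,(x,y))$ is also the sign of $t=6(y-a^\top x)+3$. For large $n$ we have $3\le|t|\le2^L$ with $L=17n$. Moreover $|t|$ is a multiple of $3$, so it is not a power of $2$. Let
$$f(t)=\prod_{i=0}^L(t+2^i)^2,$$
so that $f(t)$ and $f(-t)$ are positive for all such $t$.

If $t>0$, then $|t-2^i|/(t+2^i)\le1$ for every $i$. This ratio is at most $1/3$ for the index with $2^i\le t<2^{i+1}$. Hence $f(-t)/f(t)\le1/9$ when $t>0$, and by symmetry $f(-t)/f(t)\ge9$ when $t<0$.

Let $t_1,t_2$ be the values of $t$ for the two copies. The polynomial
$$f(t_1)f(t_2)-f(-t_1)f(t_2)-f(t_1)f(-t_2)=f(t_1)f(t_2)\Big(1-\frac{f(-t_1)}{f(t_1)}-\frac{f(-t_2)}{f(t_2)}\Big)$$
is positive if $t_1,t_2>0$ and negative otherwise. For each fixed row, it has degree at most $4L+4$ in the $2n+2$ coordinates of the column. Using the monomials in these coordinates as features gives sign-rank at most
$$\binom{4L+2n+6}{2n+2}\le2^{70n+6}.\qquad∎$$

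### Disclosure of AI Use

The results and text of this paper were produced by an AI system. The proofs have not been formally verified.

## A Technicalities for Completing Theorem 1.1 and Corollary 1.2

It remains to prove Proposition 2.1 and to derive the corollary.

**Normalizing a sign representation.** We use the following result.

**Theorem A.1 (Forster [For02]).** *Let $z_1,\dots,z_K\in\mathbb R^r$, with $K\ge r$, be such that every $r$ of them are linearly independent. Then there is an invertible matrix $T$ such that the unit vectors $\bar z_i=Tz_i/\|Tz_i\|$ satisfy $\frac1K\sum_i\bar z_i\bar z_i^\top=\frac1rI_r$.*

**Lemma A.2.** *Let $M$ be a finite sign matrix of sign-rank $r$, and let $\mu$ be a distribution on its rows. There are vectors $u_i,v_j\in\mathbb R^r$ of norm at most $1$ such that $M_{ij}\langle u_i,v_j\rangle>0$ for all $i,j$, and*
$$\mathbb E_{i\sim\mu}|\langle u_i,v_j\rangle|\ge\frac1{2r}\qquad\text{for every }j.$$

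*Proof.* Choose a distribution $\mu'$ with full support and rational probabilities, within total variation distance $1/(2r)$ of $\mu$. Let $K\ge r$ be a common denominator of these probabilities.

Start from any sign representation of $M$ in $\mathbb R^r$, and make $K\mu'(i)$ copies of the vector of row $i$. All the sign conditions are strict, so we can perturb the copies into general position without changing a sign.

Apply Theorem A.1 to the copies. Apply $(T^{-1})^\top$ to the column vectors and normalize them, calling the results $v_j$. The signs are unchanged. For every $j$, the average of $\langle\bar z,v_j\rangle^2$ over the copies is $1/r$. Hence the average of $|\langle\bar z,v_j\rangle|$ is at least $1/r$.

Let $u_i$ be the mean of the normalized copies of row $i$. Their inner products with $v_j$ all have the sign $M_{ij}$, so $\mathbb E_{i\sim\mu'}|\langle u_i,v_j\rangle|\ge1/r$. Replacing $\mu'$ by $\mu$ loses at most $1/(2r)$. ∎

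**From integer to real inputs (proof of Proposition 2.1).** Let $B=2^{4n}$, so that $W=B^2$. Call a key *bounded* if all its entries lie in $[-n,n]$. For large $n$, the random key $\mathbf A$ is bounded with probability at least $1/2$.

For a bounded key $A$, a unit vector $x$, and $y\in[-1,1)^2$, round entrywise:
$$\hat A=\lfloor BA\rfloor,\qquad\hat x=\lfloor Bx\rfloor,\qquad\hat y=\lfloor B^2y\rfloor .$$
All the entries lie in $\mathcal I$. Apply Lemma A.2 to $M_n$, taking $\mu$ to be the law of $\hat{\mathbf A}$ conditioned on $\mathbf A$ being bounded. Define

- $u(A)=u_{\hat A}$ if $A$ is bounded, and $u(A)=0$ otherwise;
- $v(x,y)=v_{(\hat x,\hat y)}$ if $y\in[-1,1)^2$, and $v(x,y)=0$ otherwise.

Item 2 holds by definition. Item 3 follows from Lemma A.2, with a factor $1/2$ for the probability that the key is bounded.

For item 1, let $y=A^\top x+b$. We may assume that $A$ is bounded and $y\in[-1,1)^2$, since otherwise $P=0$. Rounding changes each product $B^2A_{il}x_i$ by at most $Bn+B+1$. Therefore
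$$\big\|\hat y-\hat A^\top\hat x-B^2b\big\|_\infty\le1+n(Bn+B+1)\le4n^2B .$$
Since $20k\le10n/3$, we have $4n^2B<B^2\delta/2$ for large $n$. So if $|b_1|,|b_2|\ge\delta/2$, each coordinate of $\hat y-\hat A^\top\hat x$ is nonzero and has the same sign as the corresponding coordinate of $b$. The entry of $M_n$ at $(\hat A,(\hat x,\hat y))$ is then $\mathrm{And}(b)$, and $P$ has this sign. ∎

**Communication (Corollary 1.2, item 1).** An element of $\mathcal I$ is described by $8n+1$ bits, so each input to $F_n$ has at most $(n+1)(8n+1)$ bits. Given $N$, take the largest $n$ for which this is at most $N$, and let $F$ be $F_n$ with any extra bits ignored. Then $n=\Theta(\sqrt N)$.

Theorem 1.1 and the identity $\mathsf{UPP}=\log_2\operatorname{rank}_\pm\pm O(1)$ of [PS86] give both bounds. Finally, $F\wedge F$ is the intersection of two problems on the combined input, and each of them has the same sign-rank as $F$.

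**Other Boolean operations (item 2).** The class contains the constant problems. It is closed under negation and XOR, because the entrywise product of matrices of ranks $r_1$ and $r_2$ has rank at most $r_1r_2$. So it is closed under every affine $g$.

If $g$ is not affine, then one of its second differences over $\mathbb F_2$, in two distinct coordinates, is nonzero at some point. Fix the other coordinates according to that point. What remains is a function of two bits that is true on an odd number of inputs. Such a function is AND up to negations of its inputs and output. Closure under $g$ would therefore imply closure under intersection, contradicting item 1.

**Dimension complexity (item 3).** Each row of $M_n$ is an intersection of two halfspaces on $\mathcal I^{n+2}\subset\mathbb R^{n+2}$. This gives the bound over the reals.

For the hypercube, write each coordinate in two's complement. An integer is an affine function of its bits, so each row of $M_n$ becomes an intersection of two halfspaces on $\{\pm1\}^{(n+2)(8n+1)}$. Taking the largest $n$ with $(n+2)(8n+1)\le N$ gives the bound $2^{\Omega(\sqrt N)}$. ∎
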